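# Deift's conjecture fails for analytic data, even in the mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real-analytic limit-periodic initial data whose KdV evolution is global, bounded and limit-periodic in space at every time, but is not Besicovitch almost periodic in time at any point. In particular, the Weyl version of Deift's conjecture is false. The same construction gives a reflectionless counterexample to the original conjecture on a Widom domain without the Direct Cauchy Theorem. We also show that the original conjecture fails for generic analytic quasi-periodic data with two frequencies.

## 1. Introduction

Deift [De] conjectured that solutions of

$$u_t-6uu_x+u_{xxx}=0$$

with almost periodic initial data are almost periodic in time. This is known for periodic data [MT], for limit-periodic data with superexponentially good periodic approximations [Eg], and for small analytic quasi-periodic data with Diophantine frequencies [BDGL]. Under a summability condition on the gaps, it is also known for reflectionless data whose resolvent set is a Widom domain with the Direct Cauchy Theorem (DCT) [EVY].

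When the gaps accumulate at one point, Yuditskii [Y] showed that DCT fails exactly when an $L^1$ extremal problem for entire functions of zero type has a finite value. If DCT fails and the frequencies are rationally independent, reflectionless operators are not almost periodic even in space [VY, DY]. Damanik, Lukić, Volberg and Yuditskii [DLVY] therefore proposed a program for finding a counterexample on a Widom domain without DCT and with rationally *dependent* frequencies.

The best negative results so far are the following. Chapouto, Killip and Vişan [CKV] found continuous almost periodic data whose evolution develops discontinuities. They also proved that bounded solutions are unique. The recent preprint [F] gives smooth limit-periodic data for which almost periodicity in time fails.

On the other hand, Damanik, Li and Strungaru [DLS] proved Weyl almost periodicity in the Widom setting. They showed that the counterexamples then known or proposed are Weyl almost periodic, and left the accordingly modified conjecture open. We disprove it, even for a larger class of functions.

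A bounded function $f$ on $\mathbb R^d$ is *Besicovitch almost periodic* if for every $\varepsilon>0$ there is a trigonometric polynomial $P$ with

$$\limsup_{T\to\infty}\,(2T)^{-d}\int_{[-T,T]^d}|f-P|<\varepsilon .$$

Bohr, Stepanov and Weyl almost periodicity each imply this property.

Call a smooth solution $u$ on $\mathbb R^2$ *regular* if it has these three properties.

- **(R1)** $u(\cdot,t)$ is holomorphic and bounded in a strip, with width and bound independent of $t$.
- **(R2)** $u(\cdot,t)$ is limit-periodic, with $|u(x+2^kj,t)-u(x,t)|\le C_t\exp(-2^k/(3k^3))$ for all $x\in\mathbb R$, $j\in\mathbb Z$, $k\ge1$.
- **(R3)** $-\partial_x^2+u(\cdot,t)$ is reflectionless. Its spectrum $E$ is a half-line with gaps that accumulate only at its endpoint.

By Galilean invariance and [CKV], the unique bounded solution with datum $u(\cdot,0)+c$ is
$$u^c(x,t)=u(x+6ct,t)+c .$$

**Theorem 1.** *There is a regular solution $u$ that is not Besicovitch almost periodic on $\mathbb R^2$. Moreover, for almost every $c$ and every $x$, the function $t\mapsto u^c(x,t)$ is not Besicovitch almost periodic.*

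**Theorem 2.** *There is a regular solution $u$ such that $\mathbb C\setminus E$ is a Widom domain without DCT and $\{u(\cdot,t):t\in\mathbb R\}$ is not precompact in $L^\infty$. For almost every $c$ and every $x$, the function $t\mapsto u^c(x,t)$ is not Bohr almost periodic.*

**Theorem 3.** *Let $X$ be a Banach space of real functions, continuously embedded in $C(\mathbb R^2/\mathbb Z^2)$, that contains the trigonometric polynomials as a dense subspace. For a residual set of $(\alpha,V)\in\mathbb R\times X$, no solution with datum $V(x,\alpha x)$ is a Bohr almost periodic function of $t$ with values in $L^\infty$.*

To my knowledge all three results are new. Theorem 2 reaches the goal of [DLVY], without using their auxiliary conjectures. By (R2), the superexponential rate in [Eg] cannot be relaxed to $\exp(-cL/\log^3L)$, where $L$ is the period. Theorem 3 applies to small analytic data, so the Diophantine condition in [BDGL] cannot be dropped. It does not assert that bounded global solutions exist, and large Diophantine data are not treated here.

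The idea of using rationally dependent frequencies comes from [DLVY]. We take the frequencies $2^{-k}$ and write the solution as a theta series of infinite genus, which is nearly diagonal in a basis of tent functions. At $t=0$, a reflection symmetry hides the $k$-th binary digit of $x$. The flow eventually breaks this symmetry, and the digit then has an effect of order one.

## 2. The spectrum

Fix $h\in\{0,1\}$ and a large constant $M$. Theorem 1 uses $h=1$ and Theorem 2 uses $h=0$. Put

$$h_k=h+\frac M{(k+1)^2},\qquad d_k=2^k(h_k-h_{k+1})\ge\frac{M2^k}{(k+2)^3}\qquad(k\ge0),$$

and $\varepsilon_k=\exp(-3k^3-2^k/k^3)$ for $k\ge1$.

Let $\Pi_N$ be the quadrant $\{w=\xi+iy:\xi,y>0\}$ with the *teeth*
$$S_k=\{2^{-k}+iy:0<y\le h_k\},\qquad 0\le k\le N,$$
removed. Call the positive imaginary axis the *wall* and the positive real axis the *base*.

Let $\lambda_N:\Pi_N\to\mathbb C_+$ be the conformal map with $\lambda_N(w)=\pi^2w^2+O(w^{-2})$. It sends the wall to a half-line $(-\infty,\lambda_*)$, the tooth $S_k$ to a gap $(\lambda_k^-,\lambda_k^+)$, and the base to a finite-gap set $E_N$.

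By reflection, $\lambda_N$ is a univalent function of $w^2$ outside a fixed disc. By Carathéodory's kernel theorem and reflection, $\lambda_N$ converges to the conformal map of $\Pi_\infty$, and each gap and band converges to a nondegenerate interval.

The image of the rectangle $(0,2^{-k})\times(h_{k+1},h_k)$, together with its mirror image, is a ring of modulus $d_k/2$. It separates $[\lambda_*,\lambda_k^-]$ from $[\lambda_k^+,\infty)$. For large $M$ this gives $\lambda_k^--\lambda_*\le\frac12(\lambda_k^+-\lambda_*)$, uniformly in $N$. So $E_N$ converges to a set $E$ of the form in (R3).

### Finite-gap solutions

Let $W=A+iB$ be the abelian integral of the KdV flow. It is analytic in $\Pi_N$, with $W=4\pi^2w^3+O(1/w)$. It satisfies $B=0$ on the base, $A=0$ on the wall, and $A=\zeta_k$, a constant, on $S_k$.

For $c\in\mathbb R^{N+1}$ define the quadratic form

$$\mathcal E(c)=\pi\min\Big\{\int_{\Pi_N}|\nabla\varphi|^2:\ \varphi=0\text{ on the wall},\ \varphi=c_k\text{ on }S_k\Big\}.$$

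Put $\eta_k=2^{-k}$. For every $\beta\in\mathbb R^{N+1}$, the function

$$-2\partial_x^2\log\sum_{n\in\mathbb Z^{N+1}}e^{-\mathcal E(n-\beta-x\eta-t\zeta)}\tag{1}$$

is a finite-gap solution with spectrum $E_N$. This is the Its–Matveev formula [IM] after Poisson summation. Indeed, the minimizers are real parts of abelian integrals of the first kind, so the period matrix for cycles around the gaps is $i\pi\mathcal E^{-1}$. The additive constant in that formula is the spatial mean, which vanishes by the normalization of $\lambda_N$.

We also use a theorem of Marchenko [Ma]; see also [HMR]. A potential that is reflectionless on $(\Lambda,\infty)$ and has spectrum in $[\Lambda-R^2,\infty)$ is holomorphic in $|\operatorname{Im}x|<1/R$. On smaller strips it is bounded in terms of $\Lambda$ and $R$ only.

Let $\mathcal I$ be the set of locally uniform limits of solutions (1) along sequences $N\to\infty$. This set is compact and translation invariant. Its elements solve KdV and satisfy (R1), with uniform bounds on all derivatives.

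The diagonal Green function of (1) is

$$\frac1{2\sqrt{\lambda_*-\lambda}}\prod_k\frac{\lambda-\mu_k(x,t)}{\sqrt{(\lambda-\lambda_k^-)(\lambda-\lambda_k^+)}},\qquad \mu_k\in[\lambda_k^-,\lambda_k^+].$$

This formula passes to the limit, so every element of $\mathcal I$ satisfies (R3). In particular, **no element of $\mathcal I$ is constant in $x$ at any time**.

### The main estimates

Let $\Lambda_k(\xi)$ be the tent function on $[0,2^{1-k}]$ with $\Lambda_k(2^{-k})=1$. Put $f_k=(\Lambda_k(2^{-j}))_{j\le N}$. Then $f_0=\eta$, and every vector expands as $c=\sum_k(c_k-\frac12c_{k-1})f_k$, where $c_{-1}=0$. Set

$$b_{jk}=\mathcal E(f_j,f_k),\qquad b_k=b_{kk},\qquad \nu_k=\zeta_k-\tfrac12\zeta_{k-1}.$$

**Lemma 4.** *If $M$ is large, the following hold uniformly in $N$.*

*(a) $b_0\ge\pi h_0$, and $b_k\ge2\pi2^kh_k$ for $k\ge1$. For all $k$, $b_k\le2\pi2^kh_k+C$.*

*(b) $|b_{jk}|\le\varepsilon_k$ for $j<k$.*

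*(c) $|\nu_0|,|\nu_1|\le C$. For $k\ge1$, $\nu_k\le-c_k<0$. For $k\ge2$, $|\nu_k|\le\varepsilon_k|\nu_{k-1}|$.*

*Proof.* Write $\ell=2^{1-k}$, and let $\varphi_k$ be the minimizer for $f_k$.

(a) The lower bounds follow from Cauchy–Schwarz on horizontal segments below height $h_k$. For the upper bound, use $F=\Lambda_k(\xi)\chi(y)$. Here $\chi$ equals $1$ below $h_k$, equals $0$ above $h_k+\ell$, and is linear between.

(b) In the column $(0,\ell)\times(0,h_{k-1})$ put $\psi=\varphi_j-2^j\xi$. Then $|\psi|\le1$. The function $\psi$ vanishes on both sides of the column and on all teeth inside it, and has zero normal derivative on the base. After even reflection, $|\psi|$ is subharmonic in a rectangle. Hence
$$|\psi|\le Ce^{-\pi(h_{k-1}-y)/\ell}.$$
Caccioppoli's inequality gives $\|\nabla\psi\|_{L^2(y<h_k+\ell)}\le Ce^{-\pi d_{k-1}}$.

The function $F-\varphi_k$ vanishes on the wall and the teeth, and $\int\partial_\xi F=0$. Therefore

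$$|b_{jk}|=\pi\Big|\int\nabla\varphi_j\cdot\nabla F\Big|=\pi\Big|\int\nabla\psi\cdot\nabla F\Big|\le C(M2^k)^{1/2}e^{-\pi d_{k-1}}.$$

Here $C$ is absolute, so the right side is at most $\varepsilon_k$ for large $M$.

(c) Let $G$ be $4\pi^2\operatorname{Re}w^3$ times a fixed radial cutoff that vanishes on a disc containing the teeth and equals $1$ near infinity. The function $A$ has zero normal derivative on the base and zero total flux through each tooth. Green's formula and Poincaré's inequality give

$$\int|\nabla(A-G)|^2=\int(A-G)\Delta G\le C\|\nabla(A-G)\|_2 .$$

Thus $\mathcal E(\zeta)\le C$, which bounds $\zeta_0$ and $\zeta_1$.

As a function of $\lambda$, $W'=dW/dw$ is a quotient of real polynomials of degrees $N+2$ and $N+1$. For real $s$, the integral of $dW-s\,dw$ over each gap vanishes. Its numerator therefore has $N+1$ real zeros, and hence only real zeros. Since $W'\sim12\lambda$, it is a Herglotz function, and
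$$p:=\operatorname{Im}W'=B_\xi=-A_y\ge12\operatorname{Im}\lambda_N>0 .$$

Let $k\ge1$, and let $\Lambda$ be Lipschitz on $[0,\ell]$ and zero at the endpoints. From $A_\xi=B_y$ we get

$$\int_0^y\!\!\int_0^\ell A_\xi\Lambda'=-\int_0^\ell p(\xi,y)\Lambda(\xi)\,d\xi\qquad(h_k\le y\le h_{k-1}).\tag{2}$$

The inverse square root singularities at the tips are integrable. Taking $\Lambda=\Lambda_k$ and $y=h_k$ gives

$$2^{k+1}h_k\nu_k=-\int_0^\ell p(\xi,h_k)\Lambda_k(\xi)\,d\xi .\tag{3}$$

Since $\lambda_N$ converges to a conformal map, (3) shows that $\nu_k\le-c_k<0$.

For $k\ge2$ put
$$m(y)=\int_0^\ell(\zeta_{k-1}\xi/\ell-A)\sin(\pi\xi/\ell)\,d\xi .$$
Then $m'=\int p\sin(\pi\xi/\ell)\,d\xi>0$. By (2), $m'(y)=(\pi/\ell)^2\int_0^ym$ on $[h_k,h_{k-1}]$. Since $m$ increases, this forces $m(h_k)>0$. Solving $m''=(\pi/\ell)^2m$ then gives
$$m'(h_{k-1})\ge m'(h_k)\cosh\pi d_{k-1}.$$
On $[0,\ell]$ we have $\Lambda_k\le\sin(\pi\xi/\ell)\le\pi\Lambda_{k-1}$. So (3) yields $|\nu_k|\le4\pi e^{-\pi d_{k-1}}|\nu_{k-1}|$. ∎

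Fix $M$, and pass to a sequence $N\to\infty$ along which all $b_{jk}$ and $\nu_k$ converge. From now on these symbols denote the limits. They satisfy Lemma 4, so $M\le b_k\le C2^k$, and $|\nu_k|\le C\varepsilon_k$ for $k\ge1$.

## 3. The solution

Let $\mathcal S$ be the space of real sequences $a=(a_k)_{k\ge0}$ with $\|a\|=\sum2^k|a_k|<\infty$. Denote its unit coordinate vectors by $\mathbf e_k$. Note that $\nu\in\mathcal S$.

For an integer sequence $n$ put

$$\Delta_0=n_0-\tfrac12,\qquad \Delta_k=n_k-\tfrac12n_{k-1}-\tfrac14,\qquad\rho_k=\Delta_k^2-\tfrac1{16}\quad(k\ge1).$$

The construction rests on the following symmetry. Given $n_{k-1}$, the number $\Delta_k$ runs over $\mathbb Z-\frac14$ if $n_{k-1}$ is even, and over the negative of this set if $n_{k-1}$ is odd. In both cases $n_k\mapsto|\Delta_k|$ is a bijection onto $\{\frac14,\frac34,\frac54,\dots\}$. Consequently:

**(★)** *The sequence $n$ is freely parametrized by $(n_0,\rho_1,\rho_2,\dots)$. Adding $2^k$ to $n_0$, with $\rho$ fixed, preserves $\Delta_1,\dots,\Delta_k$ and reverses the sign of $\Delta_{k+1}$.*

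Let $\mathcal N$ be the set of $n$ with $\rho_k=0$ for all large $k$. With $D_k=\Delta_k-a_k$, define

$$H(n,a)=b_0D_0^2+\sum_{k\ge1}b_k\big(D_k^2-\tfrac1{16}\big)+\sum_{j\ne k}b_{jk}D_jD_k,\qquad\tau(a)=\sum_{n\in\mathcal N}e^{-H(n,a)} .$$

Put
$$Q=b_0D_0^2+\sum_{k\ge1}b_k\rho_k,\qquad K(a)=1+\sum_{k\ge1}b_k(|a_k|+a_k^2).$$
We have $2|\Delta_ka_k|\le\frac12\rho_k+\frac12|a_k|+2a_k^2$. By Lemma 4(b), the off-diagonal sum in $H$ is at most $\sum2^{-k}D_k^2$ in absolute value. Hence

$$\tfrac14Q-CK(a)\le H\le4Q+CK(a).\tag{4}$$

By (★), for each $c>0$ the sum $\sum_{\mathcal N}e^{-cQ}$ is a convergent product, bounded above and below uniformly in $a_0$. So $\tau$ is continuous on $\mathcal S$, and $|\log\tau|\le CK(a)$.

In (1) take $\beta=(\frac12,\dots,\frac12)+\sum a_kf_k$, so that $n-\beta=\sum D_kf_k$. Multiply the sum in (1) by the constant $\exp\sum_{k=1}^Nb_k/16$. By (4) and dominated convergence,

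$$U_a(x,t):=-2\partial_x^2\log\tau(a+x\mathbf e_0+t\nu)\in\mathcal I\qquad\text{for every }a\in\mathcal S.$$

**Our solution is $u=U_0$.**

We will use the following consequence of the uniform derivative bounds in $\mathcal I$. Suppose two functions $x\mapsto\log\tau(a+x\mathbf e_0)$ differ by a constant plus $O(\delta)$ on an interval of length $2$, where $\delta\le1$. Then the corresponding solutions differ by $O(\delta^{1/3})$ at its centre.

Now replace $a_0$ by $a_0+2^kj$ and $n_0$ by $n_0+2^kj$, keeping $\rho$ fixed. This preserves $Q$ and changes only the signs of some $\Delta_i$ with $i>k$. If $K(a)\le K$, then $H$ changes by at most $C_K(1+Q)(\varepsilon_k+\sum_{i>k}2^i|a_i|)$. By (4),

$$|\log\tau(a+2^kj\mathbf e_0)-\log\tau(a)|\le C_K\Big(\varepsilon_k+\sum_{i>k}2^i|a_i|\Big).\tag{5}$$

Taking $a=x\mathbf e_0+t\nu$ proves (R2). Thus $u$ is regular.

### Spatial shifts seen along a line

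Let $\Gamma\subset\mathcal S$ be the group generated by the vectors $\mathbf e_k-\frac12\mathbf e_{k+1}$, $k\ge0$. Relabelling $n_k$ shows that $\tau$ is $\Gamma$-periodic. Note that $\mathbf e_k\equiv2^k\mathbf e_0\pmod\Gamma$.

**Lemma 5.** *For almost every $v$, the following holds for all large $k$. For each $y\in\mathbb R$ there is $s=s_k(y)\in[0,e^{10k^3}]$ such that*

$$vs\,\mathbf e_0+s\nu\in\Gamma+(y+4^k\mathbb Z)\mathbf e_0+r,\qquad\|r\|\le e^{-k^2}.$$

*Proof.* By Dirichlet's theorem there is a positive multiple $t_k\le e^{9k^3}$ of $4^k$ with $\operatorname{dist}(t_k\nu_j,\mathbb Z)\le e^{-8k^2}$ for $1\le j\le k$. Since $|\nu_j|\le C\varepsilon_j$, there is a real $x_k$ with
$$t_k\nu\equiv x_k\mathbf e_0+r_k\pmod\Gamma,\qquad\|r_k\|\le2^{k+2}e^{-8k^2}.$$

Put $\gamma=(vt_k+x_k)/4^k$ and $L=\lceil e^{2k^2}\rceil$. In any unit interval, the set of $v$ with $\operatorname{dist}(p\gamma,\mathbb Z)\le L^{-2}$ for some $1\le p\le L$ has measure at most $2/L$. By Borel–Cantelli, almost every $v$ avoids these sets for all large $k$.

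For such $v$, some $p\le L$ has $L^{-2}<\operatorname{dist}(p\gamma,\mathbb Z)\le L^{-1}$. Hence the numbers $i\gamma$, $0\le i\le L^3$, are $L^{-1}$-dense modulo $1$. Choose $i$ with $i\gamma$ within $L^{-1}$ of $y/4^k$ modulo $1$, and take $s=it_k$. ∎

## 4. Proof of Theorem 1

Let $h=1$. In this section $l$ is large, and $o(\cdot)$ refers to $l\to\infty$. For $m\in\mathbb Z$ define

$$Z_m(a)=\sum_{\substack{n_0,\dots,n_{l-2}\\ n_{l-1}=m}}\exp\Big(-\sum_{i,j<l}b_{ij}D_iD_j\Big),\qquad\chi_m(s)=\sum_{n\in\mathbb Z}e^{-b_l(n-m/2-1/4-s)^2},$$

and put $\tau_l(a)=\sum_mZ_m(a)\chi_m(a_l)$.

The function $\chi_m$ depends only on the parity of $m$. Also $\chi_{m+1}(s)=\chi_m(s+\frac12)$ and $Z_m(a+2^{l-1}\mathbf e_0)=Z_{m-1}(a)$. Thus $\tau_l$ is $2^l$-periodic in $a_0$, and

$$\tau_l(a+2^{l-1}j\mathbf e_0)=\tau_l(a+\tfrac12\mathbf e_l)\qquad(j\text{ odd}).\tag{6}$$

Call $a$ *frozen* if $|a_l|\le1$ and $\sum_{i>l}2^i|a_i|\le e^{-3l}$. There is no condition on $a_0,\dots,a_{l-1}$. Put
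$$T_l=\frac1{4|\nu_l|}\ge\frac c{\varepsilon_l}.$$
By Lemma 4(c), $x\mathbf e_0+t\nu$ is frozen whenever $|t|\le2T_l$.

**Lemma 6.** *There are constants $\gamma_l$ such that*
$$\log\tau(a+r)=\gamma_l+\log\tau_l(a)+o(1),$$
*uniformly for frozen $a$ and $\|r\|\le e^{-3l}$.*

*Proof.* Both $\tau$ and $\tau_l$ are invariant under $\mathbf e_i-\frac12\mathbf e_{i+1}$ for $i\le l-2$. Using these vectors in decreasing order of $i$, we may assume $|a_i|\le1$ for $1\le i\le l$. Then $K(a+r)\le C2^l$.

Obtain $H^\circ$ from $H(n,a)$ by setting $a_i=0$ for $i>l$ and deleting all off-diagonal terms with an index $\ge l$. By (★), $\sum e^{-H^\circ}$ is a constant multiple of $\tau_l(a)$.

Both $H(n,a+r)$ and $H^\circ$ satisfy (4) with $K=C2^l$. So in both sums, the terms with $Q>4^l$ contribute a fraction $o(1)$. For the other terms all $|D_i|\le C2^l$, and therefore
$$H(n,a+r)-H^\circ=O(2^le^{-3l}+4^ll\varepsilon_l)=o(1).\qquad∎$$

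**Lemma 7.** *Let $\omega=\pi2^{l-1}$ and $\alpha=\frac12+\sum_{i<l}2^{i+1-l}a_i$. There is $Y=Y_l(a)$, independent of $m$, such that, uniformly in $a$ and $m$,*

$$\log Z_m(a)\le-\omega(m-\alpha)^2-Y+o(2^l).$$

*If $|m-\alpha|\le1$, equality holds up to $o(2^l)$.*

*Proof.* Put $X_j=\sum_{i\le j}2^{i-j}D_i$. Then $X_j-n_j$ depends only on $a$, and $X_{l-1}=m-\alpha$. Since $D_j=X_j-\frac12X_{j-1}$, telescoping gives

$$\mathcal Q:=\pi D_0^2+2\pi\sum_{j=1}^{l-1}2^jD_j^2=\omega X_{l-1}^2+\pi\sum_{j=1}^{l-1}2^j(X_j-X_{j-1})^2 .$$

By Lemma 4,

$$0\le\sum_{i,j<l}b_{ij}D_iD_j-\mathcal Q\le C\sum_{j<l}\frac{2^jD_j^2}{(j+1)^2}.\tag{7}$$

For fixed $m$, the differences $n_j-n_{j-1}$ range independently over $\mathbb Z$. Let $Y$ be the minimum of $\pi\sum2^j(X_j-X_{j-1})^2$ over these differences. Summing $e^{-\mathcal Q}$ gives the upper bound, with error $O(l)$.

At the minimizer, $|X_j-X_{j-1}|\le\frac12$. If $|m-\alpha|\le1$, it follows that $|D_j|\le C(l-j)$. The right side of (7) is then $O(2^l/l^2)$, so this single term gives the lower bound. ∎

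The next proposition is the heart of the proof. At times comparable to $T_l$, a shift by an odd multiple of $2^{l-1}$ changes the solution on a positive proportion of space.

**Proposition 8.** *There is $c>0$ with the following property. For all large $l$, all odd $j$, all $t_0\in[T_l/2,T_l]$ and all intervals $I$ of length $2^{l+1}$,*

$$\int_{t_0}^{t_0+1}\!\!\int_I|u(x+2^{l-1}j,t)-u(x,t)|\,dx\,dt\ge c\,2^l .$$

*Proof.* Suppose that the integral is $o(2^l)$ along some sequence $l\to\infty$.

*Step 1: two terms dominate.* Evaluate $Z_m$ and $\alpha$ at $a=x\mathbf e_0+t\nu$. Then $\alpha_x=2^{1-l}$ and $\alpha_t=O(2^{-l})$. So there are an even $m$ and an interval $J\subset I$ of length $2^l/10$ on which $\alpha(x,t_0)-m\in[0.4,0.6]$. We may take $J$ at distance at least $l$ from the ends of $I$.

All estimates below are uniform for $\operatorname{dist}(x,J)\le l$ and $t\in[t_0,t_0+1]$. By Lemma 7, $Z_m$ and $Z_{m+1}$ account for all but a fraction $o(1)$ of the sums over their respective parity classes. Moreover,

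$$g:=\log\frac{Z_{m+1}}{Z_m}=2\omega\big(\alpha-m-\tfrac12\big)+o(2^l),\qquad|g|\le\frac\omega4 .\tag{8}$$

Put $s_0=\nu_lt_0\in[-\frac14,-\frac18]$ and $\sigma(s)=\log(\chi_1(s)/\chi_0(s))$. For $|s|\le\frac12$ define

$$L_s(x,t)=\log\tau\big(x\mathbf e_0+t\nu+(s-s_0)\mathbf e_l\big).$$

Then $-2\partial_x^2L_s\in\mathcal I$, and $s=s_0$ gives $u$. By Lemma 6,

$$L_s=\text{const}+\log Z_m+\log\big(1+e^{g+\sigma(s)}\big)+o(1).\tag{9}$$

Here and below, "const" is independent of $x$ and $t$.

We have $\operatorname{dist}(\frac14+s_0,\mathbb Z)\le\frac18$, $\operatorname{dist}(\frac34+s_0,\mathbb Z)\ge\frac38$ and $b_l\ge4\omega$. Hence

$$\sigma(s_0+\tfrac12)=-\sigma(s_0)\ge\omega/2-C.\tag{10}$$

Define $F(x,t)=L_{s_0}(x+2^{l-1}j,t)-L_{s_0}(x,t)$. By (6), Lemma 6 and (8)–(10),

$$F=g+\text{const}+o(1),\qquad -2F_{xx}=u(x+2^{l-1}j,t)-u(x,t).$$

*Step 2: a soliton can be inserted anywhere in $J$.* Let $x_1\in J$. By (8), (10) and the intermediate value theorem, there is $s\in[s_0,s_0+\frac12]$ with $\sigma(s)=-g(x_1,t_0)$. For this $s$,

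$$L_s-L_{s_0}=\text{const}+\log\big(1+e^{F-F(x_1,t_0)}\big)+o(1).\tag{11}$$

The left side has uniformly bounded second $x$-derivative. Taking a second difference at $(x_1,t_0)$ gives
$$F(x_1+1,t_0)-F(x_1,t_0)\le C .$$
By (8), the average of these increments over the integers $x_1\in J$ is $2\pi+o(1)$. So a proportion of them that is bounded away from zero lies in $[1,C]$.

By our assumption and Markov's inequality, we can choose such an $x_1$, and numbers $R_l\to\infty$ with $R_l\le l$, so that
$$\int_{t_0}^{t_0+1}\!\!\int_{|x-x_1|\le R_l}|F_{xx}|\to0 .$$

*Step 3: the limit.* Translate $(x_1,t_0)$ to the origin and pass to a subsequence. Then $u\to U$ and $-2\partial_x^2L_s\to U+S$, where both limits belong to $\mathcal I$. By equicontinuity, $F_{xx}\to0$ locally uniformly on $\mathbb R\times[0,1]$.

Fix $t\in[0,1]$. By (11), $S(\cdot,t)$ is the distributional limit of functions
$$-2\partial_x^2\log(1+e^{p_lx+q_l})=-\tfrac12p_l^2\operatorname{sech}^2\tfrac12(p_lx+q_l).$$
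Since $S(\cdot,t)$ is continuous, it is either zero or a soliton profile. At $t=0$ we may take $q_l=0$ and $p_l\in[1,C]$, so it is not zero. Thus for small $t\ge0$,

$$S=-2\kappa(t)^2\operatorname{sech}^2\big(\kappa(t)(x-z(t))\big),\qquad\kappa(t)>0 .$$

The functions $\kappa$ and $z$ are smooth, because $S$ is smooth and its minimum in $x$ is nondegenerate.

Subtract the KdV equations for $U+S$ and $U$, and use $S_{xxx}-6SS_x=4\kappa^2S_x$. This gives

$$S_t+4\kappa^2S_x=6(US)_x .$$

Integration over $\mathbb R$ shows that $\kappa'=0$. Then $S_t=-z'S_x$, and integration from $-\infty$ gives $6U=4\kappa^2-z'(t)$. So $U$ is constant in $x$, which is impossible in $\mathcal I$. ∎

*Proof of Theorem 1.* Let $v=6c$ be as in Lemma 5. Suppose that $f(t)=u(x_0+vt,t)$ is Besicovitch almost periodic. Choose $P$ as in the definition, for a small $\varepsilon$.

By Dirichlet's theorem there is $R$ with the following property: for every real $s$, one of $s,2s,\dots,Rs$ is a uniform $\varepsilon$-almost period of $P$. For large $k$ choose such an almost period $s^*=p\,s_k(2^k)$, with $1\le p\le R$. Write $p2^k=2^{l-1}j$ with $j$ odd. Then $k<l\le2k$.

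Apply Lemmas 5 and 6 and the $2^l$-periodicity of $\tau_l$. Uniformly in $y\in\mathbb R$ and $0\le t\le2T_l$,

$$\begin{aligned}f(t+s_k(y))&=u(x_0+y+vt,t)+o(1),\\ f(t+s_k(y)+s^*)&=u(x_0+y+vt+2^{l-1}j,t)+o(1).\end{aligned}$$

The time shifts are at most $(R+1)e^{10k^3}\le T_l$. Comparing both left sides with $P$ gives, for large $k$ and every $y$,

$$\int_0^{2T_l}|u(x_0+y+vt+2^{l-1}j,t)-u(x_0+y+vt,t)|\,dt\le15\varepsilon T_l .$$

Integrate over $0\le y\le2^{l+2}$. The resulting parallelogram contains at least $T_l/3$ disjoint boxes of the kind in Proposition 8. So the constant in that proposition is at most $180\varepsilon$. This is a contradiction for small $\varepsilon$.

Finally, suppose that $u$ is Besicovitch almost periodic on $\mathbb R^2$, with approximant $P$. Choose a uniform $\varepsilon$-almost period of $P$ of the form $(p2^k,0)$, with $p$ bounded independently of $k$. Write $p2^k=2^{l-1}j$ with $j$ odd. For large $k$, the integral of $|u(x+p2^k,t)-u(x,t)|$ over $[0,2T_l]^2$ is at most $C\varepsilon T_l^2$. This again contradicts Proposition 8. ∎

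## 5. Proof of Theorem 2

Let $h=0$. Since $\sum h_k<\infty$, the domain $\mathbb C\setminus E$ is of Widom type; see [DLVY, §3.1].

The rectangle $(2^{-k-1},2^{-k})\times(0,h_{k+1})$ gives a ring of modulus $2^kh_{k+1}$. It separates the band $I_k=[\lambda_{k+1}^+,\lambda_k^-]$ from $(-\infty,\lambda_*]$. Hence $\sum|I_k|/\operatorname{dist}(I_k,\lambda_*)<\infty$.

In the variable $z=-1-1/(\lambda-\lambda_*)$, the set $E$ has the form considered in [Y], and this estimate gives $\int_E|dz/z|<\infty$. So the constant function $1$ gives a finite value in the $L^1$ extremal problem at type zero. By [Y, Theorem 6.1], DCT fails.

Next we show that

$$\limsup_{k\to\infty}\ \sup_{x,t}|u(x+2^{k-1},t)-u(x,t)|>0 .\tag{12}$$

If $\rho_k=0$, then $n_k=\lceil n_{k-1}/2\rceil$. So each $n\in\mathcal N$ is either eventually $0$, with $\Delta_k=-\frac14$, or eventually $1$, with $\Delta_k=\frac14$. Split $\tau=\tau_-+\tau_+$ accordingly. Both parts are positive.

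Fix $a$, and index the terms of $\tau(a+x\mathbf e_0)$ by $(n_0-\lfloor x\rfloor,\rho)$. Each fixed index contributes to $\tau_+$ once $x$ is large. By (4), $\tau_-(a+x\mathbf e_0)\to0$ as $x\to+\infty$, while $\tau$ stays bounded below. Thus $\tau_+/\tau_-$ is not constant in $x$.

Now we choose times $t_k$. Start from $t=1/(b_k\nu_k)$. For $j=k-1,\dots,1$ in turn, add a number in $[0,1/|\nu_j|)$ that makes $t\nu_j$ an integer. Call the result $t_k$. By Lemma 4(c), there is a real $x_k$ such that

$$x_k\mathbf e_0+t_k\nu\equiv a^{(k)}+\mathbf e_k/b_k\pmod\Gamma,\qquad a_0^{(k)}=0,\quad|a_j^{(k)}|\le2\varepsilon_j\ \ (j\ge1).$$

Along a subsequence, $a^{(k)}\to a$ in $\mathcal S$. The numbers $K(a^{(k)}+\mathbf e_k/b_k)$ are bounded. For fixed $n$, the extra term $\mathbf e_k/b_k$ changes $H$ by $-2\Delta_k+o(1)$. By (★), a shift of $x$ by $2^{k-1}$ reverses the sign of $\Delta_k$. Dominated convergence therefore gives

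$$\begin{aligned}\tau((x+x_k)\mathbf e_0+t_k\nu)&\to(e^{-1/2}\tau_-+e^{1/2}\tau_+)(a+x\mathbf e_0),\\ \tau((x+x_k+2^{k-1})\mathbf e_0+t_k\nu)&\to(e^{1/2}\tau_-+e^{-1/2}\tau_+)(a+x\mathbf e_0).\end{aligned}$$

The logarithm of the ratio of these limits is bounded and nonconstant in $x$. Its second derivative is therefore not identically zero. This proves (12).

For any $v$, precompactness of $\{u(\cdot+vt,t):t\in\mathbb R\}$ in $L^\infty$ would make the convergence in (R2) uniform in $t$. By (12), this set is never precompact.

Finally, let $v=6c$ be as in Lemma 5, and put $f_y(t)=u(x_0+y+vt,t)$. By that lemma, (5) and the continuity of $\tau$, we have $f_0(t+s_k(y))\to f_y(t)$ for all $y$ and $t$. Suppose $f_0$ is Bohr almost periodic. Then each of its $\varepsilon$-almost periods is an $\varepsilon$-almost period of every $f_y$. So $t\mapsto u(\cdot+vt,t)$ is almost periodic in $L^\infty$ and has precompact range, a contradiction. ∎

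## 6. Proof of Theorem 3

A *bounded solution* is a bounded distributional solution that is weak-$*$ continuous in $t$. By [CKV, Theorem 1.2], it is determined by its initial value.

**Lemma 9.** *Let $u_i$ be solutions on $\mathbb R^2$ with $|u_i|\le K$. Then a subsequence converges to a bounded solution, weak-$*$ in $x$ and locally uniformly in $t$.*

*Proof.* This is a compensated compactness argument. Fix a test function $\phi$ with $\int\phi=1$. Define $w_i$ by
$$\partial_xw_i=u_i,\qquad(\partial_t+\partial_x^3)w_i=3u_i^2,\qquad\int w_i(x,0)\phi(x)\,dx=0 .$$
The $w_i$ are uniformly Lipschitz in $x$, and their integrals against any test function are uniformly Lipschitz in $t$. So along a subsequence, $w_i\to w$ locally uniformly and $3u_i^2\to F$ weak-$*$. Put $u=w_x$. Then $(\partial_t+\partial_x^3)w=F$.

Since $w_x$ and $F$ are bounded, mollification gives

$$(\partial_t+\partial_x^3)(w^2)=2wF+3(u^2)_x .$$

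The same identity holds for each $w_i$, with $3u_i^2$ in place of $F$. Passing to the limit there gives the right side $2wF+F_x$. Hence $F_x=3(u^2)_x$, and $u$ solves KdV. ∎

*Proof of Theorem 3.* Discard the meagre set where $\alpha$ is rational or $V$ is constant. For $K,L,1/\varepsilon\in\mathbb N$ and $n\in\mathbb Z^2\setminus\{0\}$, let $\mathcal F$ be the set of remaining pairs $(\alpha,V)$ such that:

- $|\widehat V(n)|\ge3\varepsilon$;
- there is a global solution with datum $V(x,\alpha x)$ and $|u|\le K$;
- every interval $[T,T+L]$ contains a time $s$ with $\|u(\cdot,s)-u(\cdot,0)\|_\infty\le\varepsilon$.

Every remaining pair with an almost periodic solution lies in one of these countably many sets. It suffices to show that each is nowhere dense.

Suppose $\mathcal F$ is dense in an open set $O$. Choose $(p/q,V)\in O$, where $V$ is a trigonometric polynomial and $p/q$ is in lowest terms with $q>2\deg V$. For small $\delta$, the pair $(p/q,V_\delta)$ also lies in $O$, where
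$$V_\delta=V+\delta\cos2\pi(q\theta_2-p\theta_1).$$

Let $u_\theta$ be the smooth $q$-periodic solution with datum $V(x,px/q+\theta)$, and put $B(\theta)=\cos2\pi q\theta$. The solution with datum $V_\delta(x,px/q+\theta)$ is a Galilean transform of it:

$$u_{\theta,\delta}(x,t)=u_\theta(x+6\delta B(\theta)t,t)+\delta B(\theta).$$

Fix $T$ and $\delta$. Take $(\alpha_i,V_i)\in\mathcal F$ converging to $(p/q,V_\delta)$, with return times $s_i\to s(\delta)\in[T,T+L]$. Given $\theta$, translate the corresponding solutions by integers $x_i$ with $\alpha_ix_i\to\theta\pmod1$. Lemma 9 and uniqueness give

$$\|u_{\theta,\delta}(\cdot,s(\delta))-u_{\theta,\delta}(\cdot,0)\|_\infty\le\varepsilon\qquad\text{for every }\theta .\tag{13}$$

Put $\kappa=2\pi(n_1+n_2p/q)\ne0$. Let $c_\delta(\theta,t)$ be the Fourier coefficient of $u_{\theta,\delta}(\cdot,t)$ at frequency $\kappa$. Then

$$c_\delta(\theta,t)=e^{6i\kappa\delta B(\theta)t}c_0(\theta,t),\qquad|c_0(\theta,0)|=|\widehat V(n)|\ge3\varepsilon .$$

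By the equation and conservation of the $L^2$ norm, $|\partial_tc_\delta|\le C$ uniformly.

Fix a finite set of more than $CL/\varepsilon+1$ small values of $\delta$. Take $T$ so large that $6|\kappa(\delta-\delta')|T\ge\pi$ for any two of them. Some two of them satisfy $|s(\delta)-s(\delta')|\le\varepsilon/C$. Put $s=s(\delta)$, and choose $\theta$ with $6\kappa(\delta-\delta')B(\theta)s=\pi$.

Then $z:=c_\delta(\theta,s)=-c_{\delta'}(\theta,s)$. By (13),
$$|z-c_0(\theta,0)|\le\varepsilon,\qquad|z+c_0(\theta,0)|\le2\varepsilon .$$
Hence $|c_0(\theta,0)|\le\frac32\varepsilon$, a contradiction. ∎

## References

[BDGL] I. Binder, D. Damanik, M. Goldstein, M. Lukić, *Almost periodicity in time of solutions of the KdV equation*, Duke Math. J. 167 (2018), 2633–2678.

[CKV] A. Chapouto, R. Killip, M. Vişan, *Bounded solutions of KdV: uniqueness and the loss of almost periodicity*, Duke Math. J. 173 (2024), 1227–1267.

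[De] P. Deift, *Some open problems in random matrix theory and the theory of integrable systems*, Contemp. Math. 458 (2008); part II, SIGMA 13 (2017).

[DLS] D. Damanik, L. Li, N. Strungaru, *Almost periodicity properties arising from the Sodin–Yuditskii theory*, arXiv:2610.36403.

[DLVY] D. Damanik, M. Lukić, A. Volberg, P. Yuditskii, *The Deift conjecture: a program to construct a counterexample*, arXiv:2111.09345.

[DY] D. Damanik, P. Yuditskii, *Counterexamples to the Kotani–Last conjecture for continuum Schrödinger operators via character-automorphic Hardy spaces*, Adv. Math. 293 (2016).

[Eg] I. Egorova, *The Cauchy problem for the KdV equation with almost periodic initial data whose spectrum is nowhere dense*, Adv. Soviet Math. 19 (1994).

[EVY] B. Eichinger, T. VandenBoom, P. Yuditskii, *KdV hierarchy via Abelian coverings and operator identities*, Trans. Amer. Math. Soc. Ser. B 6 (2019).

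[F] *Failure of time almost periodicity for KdV and the defocusing cubic NLS with smooth limit-periodic initial data*, arXiv:2612.10534.

[HMR] I. Hur, M. McBride, C. Remling, *The Marchenko representation of reflectionless Jacobi and Schrödinger operators*, arXiv:1401.7704.

[IM] A. Its, V. Matveev, *Schrödinger operators with finite-gap spectrum and $N$-soliton solutions of the Korteweg–de Vries equation*, Theoret. Math. Phys. 23 (1975).

[Ma] V. Marchenko, *The Cauchy problem for the KdV equation with non-decreasing initial data*, in: What is Integrability?, Springer, 1991.

[MT] H. McKean, E. Trubowitz, *Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points*, Comm. Pure Appl. Math. 29 (1976).

[VY] A. Volberg, P. Yuditskii, *Kotani–Last problem and Hardy spaces on surfaces of Widom type*, Invent. Math. 197 (2014).

[Y] P. Yuditskii, *On $L^1$ extremal problem for entire functions*, arXiv preprint, April 2012.
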